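\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\di[1]{\hbox{$#1$-dim}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Dimension growth and property A]{Dimension growth of groups is at most quadratic or exponential}
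\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F69; Secondary 05C15, 51F30}
\keywords{Dimension growth, property A, amenable group, fractional coloring, Thompson group}

\begin{abstract}
We prove that a finitely generated group, or a graph of bounded degree, has Yu's property A if and only if its dimension growth is at most quadratic. Otherwise the dimension growth is exponential. This answers a question of Dranishnikov and Sapir, and shows that all finitely generated amenable groups have at most quadratic dimension growth. The exponent $2$ is optimal, already for solvable groups. For every control function, we determine the controlled dimension growth in terms of expansion of bounded sets, up to a quadratic factor and a factor $2$ in the scale. The main tool is a rounding theorem: in a graph of maximal degree $q$, passing from fractional colorings to colorings costs a factor $O(\log^2q)$, regardless of the number of vertices.
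\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Asymptotic dimension \cite{Gr1} and property A \cite{Yu} are two of the basic coarse invariants of a finitely generated group. Groups of finite asymptotic dimension have property A, and groups with property A embed coarsely into Hilbert space and satisfy the coarse Baum--Connes conjecture. The second class is much larger than the first. It contains all amenable groups and all linear groups \cite{GHW}, while already $\Z\wr\Z$ is infinite dimensional. For infinite dimensional spaces Gromov \cite{Gr2} proposed to study the dimension as a function of the scale. We use the following form of this notion, taken from the paper of Dranishnikov and Sapir \cite{DS}.

\begin{defin}
Let $U$ be a subset of a metric space $X$ and let $\lambda>0$. Join two points of $U$ if their distance is at most $\lambda$. The components of the resulting graph are the $\lambda$-{\em clusters} of $U$. We call $U$ $(\lambda,D)$-{\em scattered} if all of them have diameter at most $D$. The number $\di{(\lambda,D)}(X)$ is the least $n$ such that $n+1$ such sets ({\em colors}) cover $X$. The {\em dimension growth} of $X$ is the growth of the function
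$$d_X(\lambda)=\inf_D\ \di{(\lambda,D)}(X).$$
If $D=D(\lambda)$ is prescribed instead, one speaks of {\em controlled} dimension growth.
\end{defin}

Let $v_X(\lambda)=\sup_x|B(x,\lambda)|$, where balls are closed. All our spaces have {\em bounded geometry}, that is, $v_X(\lambda)<\infty$ for every $\lambda$.

\begin{defin}
The space $X$ has {\em property A} if for all $r,\ve>0$ there are a number $S$ and probability vectors $\xi_x\in\ell_1(X)$, $x\in X$, such that $\supp\xi_x\subseteq B(x,S)$, and $\|\xi_x-\xi_y\|_1\le\ve$ whenever $\dist(x,y)\le r$.
\end{defin}

Greedy coloring gives $d_X\le v_X$, so the dimension growth of a group is at most exponential. Dranishnikov \cite{Dr} proved that polynomial dimension growth implies property A, and Ozawa \cite{Oz} showed that subexponential growth suffices. Dranishnikov and Sapir asked whether the converse of Ozawa's theorem holds for groups and for graphs of bounded degree \cite[Question 2.13]{DS}; see also \cite{Op}.

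Subexponential upper bounds have been obtained under additional geometric assumptions. They are known for certain wreath products and for solvable subgroups of the R.~Thompson group $F$ \cite{Dr,DS}, for coarse median spaces of finite rank (for a variant of $d_X$) \cite{ANWZ}, and for spaces of volume growth $\exp(O(r^\alpha))$ with $\alpha<1$ \cite{GMRS}. Greb\'ik, Marks, Rozho\v n and Shinko \cite{GMRS} record the general question as open, as well as its special case for amenable groups, and single out the group $\Z\wr(\Z\wr\Z)$. A positive answer for amenable groups is a necessary step in their proposed approach to Weiss's hyperfiniteness problem.

In this paper we answer the question, with a bound much smaller than the one asked for. Logarithms are natural.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that every metric space $X$ of bounded geometry with property A satisfies
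$$d_X(\lambda)\le C\log^2\bigl(2v_X(\lambda)\bigr)\qquad\text{for all }\lambda>0.$$
\end{theorem}

The bound does not depend on the function $S(r,\ve)$ in the definition of property A. For groups it leads to a gap.

\begin{theorem}\label{t:gap}
Let $X$ be a finitely generated group or a connected graph of bounded degree.
\begin{enumerate}
\item If $X$ has property A, then $d_X(\lambda)=O(\lambda^2)$.
\item Otherwise there is $c>0$ such that $d_X(\lambda)\ge e^{c\lambda}$ for all large $\lambda$.
\end{enumerate}
In particular, finitely generated amenable groups and finitely generated linear groups have at most quadratic dimension growth, and no group has dimension growth strictly between quadratic and exponential.
\end{theorem}

Part (2) is essentially Ozawa's theorem, and the new statement is part (1). Its exponent cannot be lowered: we show in Section~\ref{s:lower} that the dimension growth of $\Z\wr(\Z\wr\Z)$ lies between $\lambda^2/\log^3\lambda$ and $\lambda^2$.

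Theorem~\ref{t:main} is a special case of a result about all spaces and all control functions. It was observed in \cite[Section 2]{DS} that expansion of bounded sets forces the dimension to be large. We prove that, up to the factor $\log^2v_X$, there is no other obstruction. Write $N_r(A)=\bigcup_{a\in A}B(a,r)$. A {\em weight} on $X$ is a nonzero finitely supported function $w\colon X\to[0,\infty)$, regarded as a measure. Put
$$\ex_X(r,D)=\sup_w\ \min\left\{\frac{w(N_r(A))}{w(A)}\ :\ \emptyset\ne A\subseteq\supp w,\ \diam A\le D\right\},$$
where the supremum is over all weights.

\begin{theorem}\label{t:control}
There is an absolute constant $C$ such that for every metric space $X$ of bounded geometry and all $\lambda>0$, $D\ge0$,
$$\ex_X(\lambda/2,D)\ \le\ \di{(\lambda,D)}(X)+1\ \le\ C\,\ex_X(\lambda,D)\,\log^2\bigl(2v_X(\lambda)\bigr).$$
\end{theorem}

An upper bound on expansion easily yields a {\em random} scattered set which contains each point with a definite probability. The difficulty is to cover {\em all} points by few scattered sets. Independent samples cover an $n$-point space after about $\log n$ steps, as in \cite{Lo}. When the random set is produced by a local rule, the Lov\'asz Local Lemma replaces $n$ by the volume of a ball of radius comparable with $D$. But property A gives no bound on $D$. We remove this dependence by the following combinatorial theorem.

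\begin{defin}
A family $\cC$ of sets of vertices of a graph is {\em admissible} if it is closed under taking subsets, and $U\cup U'\in\cC$ whenever $U,U'\in\cC$ are disjoint and no edge joins them.
\end{defin}

\begin{theorem}\label{t:round}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a finite graph with all degrees less than $b$, where $b\ge2$, and let $\cC$ be an admissible family. Suppose that some random member of $\cC$ contains each vertex with probability at least $p>0$. Then the vertices of $\Gamma$ can be covered by at most $Cp^{-1}\log^2b$ members of $\cC$.
\end{theorem}

For example, independent sets form an admissible family. So the chromatic and fractional chromatic numbers satisfy
$$\chi(\Gamma)\le C\chi_f(\Gamma)\log^2b.$$

To prove Theorem~\ref{t:round} we start with a very long list of members of $\cC$ and halve it repeatedly, as is customary in discrepancy theory \cite{Ma}. The sets are arranged in pairs, and a Lipschitz function on $\Gamma$ decides which set of a pair is kept at a given place. These functions are constructed in Section~\ref{s:core}, which is the heart of the paper. We obtain them by minimizing the {\em spectral radius} of a matrix whose entries penalize all local defects. The spectral radius dominates every single entry, and yet its derivatives are averages. This is what allows an averaging argument to control every vertex.

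\section{Preliminaries}

\subsection{Expansion and random scattered sets}

Note that $1\le\ex_X(r,D)\le v_X(r)$, as one sees by taking for $A$ a point of maximal weight. The next two lemmas are a quantitative form of the known fact that property A implies metric sparsification \cite{CTWY,BNSWW}.

\begin{lemma}\label{l:A}
If $X$ has property A, then for every $\lambda$ there is $D$ such that $\ex_X(\lambda,D)\le2$.
\end{lemma}

\begin{proof}
Take $\xi$ and $S$ for $r=\lambda$ and $\ve=1/v_X(\lambda)$. For $z\in X$ and $t>0$ the set $A_{z,t}=\{x:\xi_x(z)>t\}$ has diameter at most $2S$. For every weight $w$ we have $\sum_z\int_0^\infty w(A_{z,t})\,dt=w(X)$ and
$$\sum_z\int_0^\infty w(N_\lambda(A_{z,t}))\,dt=\sum_xw(x)\sum_z\max_{y\in B(x,\lambda)}\xi_y(z)\le2w(X).$$
So one of these sets satisfies $w(A)>0$ and $w(N_\lambda(A))\le2w(A)$. Intersect it with $\supp w$.
\end{proof}

\begin{lemma}\label{l:frac}
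Every finite set $Y\subseteq X$ has a random $(\lambda,D)$-scattered subset which contains each point of $Y$ with probability at least $p=1/\ex_X(\lambda,D)$.
\end{lemma}

\begin{proof}
By the minimax theorem it is enough to find, for each $w\colon Y\to[0,\infty)$, a scattered set $U\subseteq\supp w$ with $w(U)\ge p\,w(Y)$. We use induction on $|\supp w|$, the case $w=0$ being trivial. Choose a nonempty $A\subseteq\supp w$ of diameter at most $D$ with $w(A)\ge p\,w(N_\lambda(A))$. Let $U'$ be the set obtained for the restriction of $w$ to $Y\setminus N_\lambda(A)$. Then $U=A\cup U'$ is as required.
\end{proof}

\subsection{Dimension growth of spaces without property A}

We need Ozawa's theorem \cite{Oz} along a subsequence of scales, so we include a proof.

\begin{lemma}\label{l:oz}
Suppose that $X$ has uniformly bounded covers $\mathcal P_i$ such that every ball of radius $r_i$ meets at most $m_i$ members of $\mathcal P_i$, and $\log(2m_i)/r_i\to0$. Then $X$ has property A.
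\end{lemma}

\begin{proof}
Omit the index $i$. For nonempty $P\in\mathcal P$ let
$$f_P(x)=\max\left\{(2m)^{-\dist(x,P)/r},\frac1{2m}\right\}-\frac1{2m}.$$
The vector $f(x)=(f_P(x))_P$ has at most $m$ nonzero coordinates, and $\|f(x)\|_1\ge1/2$. Put $\theta=(2m)^{\dist(x,y)/r}-1$. Then $|f_P(x)-f_P(y)|\le\theta\,(f_P(x)+\frac1{2m})$. Summing over the at most $2m$ relevant $P$ gives
$$\|f(x)-f(y)\|_1\le\theta(\|f(x)\|_1+1)\le3\theta\|f(x)\|_1.$$
Hence the normalized vectors differ by at most $6\theta$. Choose a point in each $P$ and use these points to push the normalized vectors forward to $X$. It remains to note that $\theta\to0$ as $i\to\infty$, uniformly for bounded $\dist(x,y)$.
\end{proof}

\section{Equidistribution by Lipschitz functions}\label{s:core}

\begin{theorem}\label{t:core}
Let $\Gamma$ be a finite graph with vertex set $Y$ and all degrees less than $b$, where $b\ge2$. Let $0<\gamma\le1/2$, and let $M$ be a positive integer with
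$$M\ge\gamma^{-18}\log^2(bM).$$
For $x\in Y$ and $1\le j\le M$ let $h_{x,j}\colon\R\to\R$ be a smooth $1$-periodic function such that $\int_0^1h_{x,j}=0$ and $|h_{x,j}|,|h'_{x,j}|,|h''_{x,j}|\le1$. Then there are functions $u_1,\dots,u_M\colon Y\to\R$ such that
\begin{enumerate}
\item $|u_j(x)-u_j(y)|\le500\gamma$ for all $j$ and all adjacent $x,y$;
\item $\bigl|\frac1M\sum_jh_{x,j}(u_j(x))\bigr|\le5\gamma^{1/5}$ for every $x\in Y$.
\end{enumerate}
\end{theorem}

Random constant functions satisfy (1), and they satisfy (2) at most vertices. The content of the theorem is that there need be no exceptional vertices, however large $Y$ is.

The proof occupies the rest of this section. We may assume that $\Gamma$ is connected. Write $x\sim y$ if $x$ and $y$ are adjacent or equal, so that each $x$ has at most $b$ such $y$. Put
$$\ell=\log(bM),\qquad T=\ell/\gamma,\qquad R=T/\gamma,\qquad\kappa=M^{-1/2}.$$
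The assumption on $M$ gives $M>10^5$, and therefore
\begin{equation}\label{e:par}
\ell\ge\log(8b)\ge1,\quad M\ge\gamma^{-2},\quad e^{-T/2}\le\frac1M,\quad\kappa\le\gamma^9,\quad T\kappa\le\gamma^8.
\end{equation}
The symbols $\nabla$ and $\Delta$ denote the usual gradient and Laplacian on $\R^M$, and $e_1,\dots,e_M$ is the standard basis.

\subsection{Two penalty functions}

The first function penalizes violations of (2). For $x\in Y$ and $a\in\R^M$ let
$$S_x(a,t)=\frac1M\sum_jh_{x,j}(a_j+t),\qquad V_x(a)=\int_0^1S_x(a,t)^4\,dt+\frac{\gamma^3}M\sum_ja_j^4.$$

\begin{lemma}\label{l:V}
The function $V=V_x$ has the following properties at every point $a$.
\begin{enumerate}
\item[(a)] $|\partial_jV-4\gamma^3a_j^3/M|\le4/M$.
\item[(b)] All eigenvalues of the Hessian of $V$ are at least $-4/M$.
\item[(c)] $V\le a\cdot\nabla V-\gamma^{-1}\Delta V+30\gamma$.
\item[(d)] $|S_x(a,0)|^5\le5V$.
\end{enumerate}
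\end{lemma}

\begin{proof}
Omit $x$ and write $V=K+L$, where $K$ is the integral. With the derivatives of $h_j$ evaluated at $a_j+t$, we have
$$\partial_jK=\frac4M\int_0^1S^3h_j',\qquad\partial_i\partial_jK=\frac{12}{M^2}\int_0^1S^2h_i'h_j'+\mathbf 1_{i=j}\frac4M\int_0^1S^3h_j''.$$
Since $|S|\le1$, this gives (a). It also gives (b), because the first term of the Hessian is positive semidefinite and $L$ is convex.

Let $m=\max_t|S(a,t)|$. The function $S(a,\cdot)$ has mean zero, so it vanishes somewhere. Thus the total variation of $S^2$ over a period is at least $2m^2$. Integration by parts and the Cauchy--Schwarz inequality give
$$\Delta K\le\frac{12}M+4\int_0^1S^3\,\partial_t^2S=\frac{12}M-3\int_0^1\bigl(\partial_t(S^2)\bigr)^2\le12\gamma^2-12m^4.$$
By the inequalities of H\"older and Young,
\begin{gather*}
\gamma|a\cdot\nabla K|\le\frac{4\gamma m^3}M\sum_j|a_j|\le4m^3(\gamma L)^{1/4}\le3m^4+\gamma L,\\
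\Delta L=\frac{12\gamma^3}M\sum_ja_j^2\le12\gamma^{3/2}L^{1/2}\le2\gamma L+18\gamma^2.
\end{gather*}
Also $a\cdot\nabla L=4L$ and $K\le m^4$. Hence
$$\Delta V-\gamma\,a\cdot\nabla V\le-9m^4-\gamma L+30\gamma^2\le-\gamma V+30\gamma^2,$$
which is (c). Finally let $s=|S(a,0)|\le1$. Since $|\partial_tS|\le1$, we get $K\ge\int_0^s(s-t)^4dt=s^5/5$.
\end{proof}

The second function penalizes violations of (1). For $g\in\R^M$ let
$$W(g)=\log\Bigl(1+e^{-T}\sum_j\bigl(e^{Rg_j}+e^{-Rg_j}\bigr)\Bigr),\qquad\sigma_j(g)=R^{-1}\partial_jW(g).$$

\begin{lemma}\label{l:W}
The function $W$ is even, positive and convex. Moreover,
\begin{enumerate}
\item[(a)] $R|g_j|-T\le W\le g\cdot\nabla W+1$;
\item[(b)] $\sum_j|\sigma_j|\le1$ and $\Delta W\le R^2$;
\item[(c)] $\sigma_j$ has the same sign as $g_j$, and $|\sigma_j|\le2\gamma^{-1}\sigma_jg_j+1/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of a sum of exponentials of affine functions is convex. So $W(g)\le g\cdot\nabla W(g)+W(0)$, and $W(0)\le2Me^{-T}\le1$. The lower bound in (a) is obvious. Part (b) and the statement about signs follow from
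$$\sigma_j=e^{-T-W}(e^{Rg_j}-e^{-Rg_j}),\qquad\partial_j^2W\le R^2e^{-T-W}(e^{Rg_j}+e^{-Rg_j}).$$
The inequality in (c) is clear if $|g_j|\ge\gamma/2$. Otherwise $|\sigma_j|\le e^{R|g_j|-T}\le e^{-T/2}\le1/M$.
\end{proof}

\subsection{Minimizing the spectral radius}

For $u=(u_1,\dots,u_M)\colon Y\to\R^M$ and $x\sim y$ put
$$H_{xy}(u)=TV_x(u(x))+TV_y(u(y))+W(u(x)-u(y))\ge0.$$
Let $A(u)$ be the symmetric matrix with entries $A_{xy}=\exp H_{xy}(u)$ for $x\sim y$, and $A_{xy}=0$ otherwise. By the Perron--Frobenius theorem its spectral radius $\rho(u)$ is a simple eigenvalue, so it depends smoothly on $u$. An entry of a symmetric matrix does not exceed the spectral radius. Therefore
\begin{equation}\label{e:entry}
H_{xy}(u)\le\log\rho(u)\qquad\text{for all }x\sim y.
\end{equation}
In particular $\rho(u)\to\infty$ as $u\to\infty$. {\em From now on $u$ is a point where $\rho$ attains its minimum.} Our goal is the estimate
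\begin{equation}\label{e:goal}
\log\rho\le929\,\ell.
\end{equation}

This estimate implies Theorem~\ref{t:core}. Indeed, \eqref{e:entry} and Lemma~\ref{l:W}(a) then give
$$|u_j(x)-u_j(y)|\le(T+929\ell)/R=\gamma+929\gamma^2\le500\gamma.$$
Taking $x=y$ in \eqref{e:entry} gives $V_x(u(x))\le465\gamma$, and (2) follows from Lemma~\ref{l:V}(d).

Let $\psi$ be the positive eigenvector of $A=A(u)$ with $\sum_x\psi(x)^2=1$. Define
$$P(x,y)=\frac{A_{xy}\psi(y)}{\rho\,\psi(x)},\qquad\pi(x,y)=\psi(x)^2P(x,y).$$
Then $P$ is an irreducible Markov kernel, and $\pi$ is a symmetric probability measure on ordered pairs $x\sim y$. We write $\E$ for the expectation with respect to $\pi$. For functions on $Y$ we use the inner product $\la f,g\ra=\sum_x\psi(x)^2f(x)g(x)$ and its norm $\|\cdot\|$. The operator $P$ is self-adjoint for this inner product. A function $f$ on $Y$ gives two functions of a pair,
$$\delta f=f(x)-f(y),\qquad\overline f=\tfrac12\bigl(f(x)+f(y)\bigr).$$
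They satisfy $\delta(fg)=\overline f\,\delta g+\overline g\,\delta f$, $(\overline f)^2\le\overline{f^2}$ and $\E\,\overline{f^2}=\|f\|^2$. The Dirichlet form of $P$ is
$$\cD(f)=\la f,(I-P)f\ra=\tfrac12\E(\delta f)^2.$$

Let $\cL$ be the span of the eigenfunctions of $I-P$ with eigenvalues at most $\kappa$. It contains the constants, so $n=\dim\cL\ge1$. We have
\begin{equation}\label{e:low}
\cD(f)\le\kappa\|f\|^2\ \text{ for }f\in\cL,\qquad\cD(f)\ge\kappa\|f\|^2\ \text{ for }f\perp\cL.
\end{equation}

For $\zeta\colon Y\to\R^M$ let $H'[\zeta]$ and $H''[\zeta]$ be the first and second derivatives of $H_{xy}(u+t\zeta)$ at $t=0$. Both are symmetric functions of the pair $(x,y)$. Put
$$q_\zeta(x)=\sum_yP(x,y)H'_{xy}[\zeta].$$

\begin{lemma}\label{l:var}
For every $\zeta$ we have $\E H'[\zeta]=0$ and
\begin{equation}\label{e:second}
\E H''[\zeta]+\E\bigl(H'[\zeta]^2\bigr)+2\la q_\zeta,(I-P)^{-1}q_\zeta\ra\ge0,
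\end{equation}
where the inverse is taken on the orthogonal complement of the constants.
\end{lemma}

\begin{proof}
Let primes denote derivatives along $u+t\zeta$ at $t=0$. By minimality $0=\rho'=\psi^{\top}A'\psi=\rho\,\E H'[\zeta]$. The second order perturbation formula for a simple eigenvalue (see \cite[Chapter II]{Ka}) reads
$$\rho''=\psi^{\top}A''\psi+2(A'\psi)^{\top}(\rho I-A)^{-1}A'\psi,$$
with the inverse taken on $\psi^\perp$. Here $A''_{xy}=A_{xy}(H''_{xy}+(H'_{xy})^2)$ and $A'\psi=\rho\,\psi q_\zeta$. Multiplication by $\psi$ takes our inner product to the Euclidean one and conjugates $\rho(I-P)$ to $\rho I-A$. So the left side of \eqref{e:second} equals $\rho''/\rho\ge0$.
\end{proof}

\subsection{The first variation}

Put $p_j(x)=\partial_jV_x(u(x))$ and $s_j(x,y)=\sigma_j(u(x)-u(y))$. For $f\colon Y\to\R$ we have
\begin{equation}\label{e:Hprime}
H'[fe_j]=2T\,\overline{p_jf}+R\,s_j\,\delta f.
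\end{equation}
So the first assertion of Lemma~\ref{l:var} says that
\begin{equation}\label{e:first}
\E(s_j\,\delta f)=-2\gamma\la p_j,f\ra\qquad\text{for all $j$ and $f$}.
\end{equation}

\begin{lemma}\label{l:max}
For all $j$ and $x$ we have $|u_j(x)|\le1/\gamma$ and $|p_j(x)|\le8/M$.
\end{lemma}

\begin{proof}
Let $f$ be the indicator function of a point $x_0$ where $u_j$ is maximal. Then $s_j\,\delta f\ge0$ on every pair, so $p_j(x_0)\le0$ by \eqref{e:first}. Lemma~\ref{l:V}(a) now gives $u_j(x_0)\le1/\gamma$. The minimum is treated in the same way. The bound on $p_j$ follows from Lemma~\ref{l:V}(a).
\end{proof}

Thus $p_j$ is uniformly small. No such bound is available for $s_j$, and the following Hardy type inequality serves as a substitute. It is important that its constant does not involve $1/\kappa$.

\begin{lemma}\label{l:hardy}
If $f\perp\cL$, then $\E\bigl(|s_j|\,\overline{f^2}\bigr)\le41\gamma^{-4}\cD(f)$ for every $j$.
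\end{lemma}

\begin{proof}
Denote the left side by $J$. Apply \eqref{e:first} to the function $f^2u_j$. Using Lemma~\ref{l:max}, the Cauchy--Schwarz inequality and $|s_j|\le1$, we get
\begin{align*}
\E\bigl(s_j\,\delta u_j\,\overline{f^2}\bigr)&=-2\gamma\la p_j,f^2u_j\ra-2\,\E\bigl(s_j\,\overline{u_j}\ \overline f\,\delta f\bigr)\\
&\le\frac{16}M\|f\|^2+\frac2\gamma\sqrt{2J\cD(f)}.
\end{align*}
By Lemma~\ref{l:W}(c),
$$J\le\frac{33}{\gamma M}\|f\|^2+\frac4{\gamma^2}\sqrt{2J\cD(f)}\le\frac{33}{\gamma M}\|f\|^2+\frac J2+\frac{16}{\gamma^4}\cD(f).$$
By \eqref{e:low} we have $\|f\|^2/M\le\kappa\|f\|^2\le\cD(f)$. Hence $J\le(66\gamma^{-1}+32\gamma^{-4})\cD(f)$, and $66\gamma^3\le9$.
\end{proof}

\subsection{The second variation}

We would like to sum \eqref{e:second} over the constant directions $\zeta=e_j$, in order to bound the average of $\Delta V$ from below. Averaging the second variation over a family of test directions is a familiar device for harmonic maps into spheres \cite{Le} and for low rank semidefinite programs \cite{MMMO}. Here it is obstructed by the last term of \eqref{e:second}, since $I-P$ may have arbitrarily small nonzero eigenvalues. We therefore use all directions in $\cL^M$. This space has dimension $nM$, while only $n$ linear conditions are needed to eliminate the small eigenvalues.

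Fix an orthonormal basis $\phi_1,\dots,\phi_n$ of $\cL$ and put
$$w=\frac1n\sum_i\phi_i^2,\qquad\text{so that}\quad\la w,1\ra=\E\,\overline w=1.$$
Inside inner products, $V$, $\nabla V$ and $\Delta V$ stand for the functions of $x$ obtained by evaluating $V_x$, $\nabla V_x$ and $\Delta V_x$ at $u(x)$.

\begin{lemma}\label{l:trace}
$\la w,\Delta V\ra\ge-200\gamma^2$.
\end{lemma}

\begin{proof}
For $q\colon Y\to\R$ let
$$\|q\|_*^2=\sup\{\la q,f\ra^2: f\perp\cL,\ \cD(f)\le1\}.$$
This equals $\la q^\perp,(I-P)^{-1}q^\perp\ra$, where $q^\perp$ is the orthogonal projection of $q$ to $\cL^\perp$. Hence
$$Q(\zeta)=\E H''[\zeta]+\E\bigl(H'[\zeta]^2\bigr)+2\|q_\zeta\|_*^2$$
is a quadratic form on the Euclidean space $\cL^M$, which has the orthonormal basis $\{\phi_ie_j\}$.

By Lemma~\ref{l:var}, $Q$ is nonnegative on the subspace $\{\zeta:q_\zeta\perp\cL\}$, whose codimension is at most $n$. So $Q$ has at most $n$ negative eigenvalues. By Lemma~\ref{l:V}(b) and the convexity of $W$, for every $\zeta$ we have
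$$Q(\zeta)\ge\E H''[\zeta]\ge-\frac{8T}M\sum_j\|\zeta_j\|^2.$$
Thus each eigenvalue is at least $-8T/M$, and
\begin{equation}\label{e:trlow}
\frac1n\sum_{i,j}Q(\phi_ie_j)=\frac1n\tr Q\ge-\frac{8T}M.
\end{equation}

Now fix $\phi=\phi_i$. We estimate the three parts of $\sum_jQ(\phi e_j)$ from above. Since $\E(\delta\phi)^2\le2\kappa$, Lemma~\ref{l:W}(b) gives
\begin{equation}\label{e:tr1}
\begin{split}
\sum_j\E H''[\phi e_j]&=2T\la\phi^2,\Delta V\ra+\E\bigl((\delta\phi)^2\Delta W(\delta u)\bigr)\\
&\le2T\la\phi^2,\Delta V\ra+2R^2\kappa.
\end{split}
\end{equation}

Put $c_j=\E(|s_j|(\delta\phi)^2)$. Then $\sum_jc_j\le2\kappa$, again by Lemma~\ref{l:W}(b). By \eqref{e:Hprime} we have $H'[\phi e_j]=\alpha_j+\beta_j$, where $\alpha_j=2T\,\overline{p_j\phi}$ and $\beta_j=Rs_j\,\delta\phi$. Here $\E\alpha_j^2\le256T^2/M^2$ by Lemma~\ref{l:max}, and $\E\beta_j^2\le R^2c_j$. So
\begin{equation}\label{e:tr2}
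\sum_j\E\bigl(H'[\phi e_j]^2\bigr)\le\frac{512T^2}M+4R^2\kappa.
\end{equation}

Finally, let $f\perp\cL$ and $\cD(f)\le1$. By symmetry $\la q_{\phi e_j},f\ra=\E\bigl((\alpha_j+\beta_j)\overline f\bigr)$. The Cauchy--Schwarz inequality, \eqref{e:low} and Lemma~\ref{l:hardy} give
$$\bigl(\E\,\alpha_j\overline f\bigr)^2\le\frac{256T^2}{M^2\kappa},\qquad\bigl(\E\,\beta_j\overline f\bigr)^2\le R^2c_j\,\E\bigl(|s_j|\,\overline{f^2}\bigr)\le41\gamma^{-4}R^2c_j.$$
Take the supremum over $f$ for each $j$ separately, and then sum over $j$:
\begin{equation}\label{e:tr3}
2\sum_j\|q_{\phi e_j}\|_*^2\le\frac{1024T^2}{M\kappa}+328\gamma^{-4}R^2\kappa.
\end{equation}

Average \eqref{e:tr1}--\eqref{e:tr3} over $i$ and compare with \eqref{e:trlow}. Since $1/M\le1/(M\kappa)=\kappa$, $T\ge1$ and $R=T/\gamma$, we obtain
$$-2T\la w,\Delta V\ra\le\bigl(1544+6\gamma^{-2}+328\gamma^{-6}\bigr)T^2\kappa\le400\gamma^{-6}T^2\kappa.$$
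It remains to use $T\kappa\le\gamma^8$ from \eqref{e:par}.
\end{proof}

\subsection{End of the proof}

We now prove \eqref{e:goal}. The function $w$ varies slowly on average:
\begin{equation}\label{e:dw}
\E|\delta w|\le\frac2n\sum_i\E\bigl|\overline{\phi_i}\,\delta\phi_i\bigr|\le2\sqrt{2\kappa}\le3\gamma^4.
\end{equation}
Apply \eqref{e:first} to $f=wu_j$, multiply by $R$ and sum over $j$. By Lemmas~\ref{l:W}(b) and~\ref{l:max},
\begin{align*}
2T\la w,u\cdot\nabla V\ra+\E\bigl(\overline w\ \delta u\cdot\nabla W(\delta u)\bigr)&=-R\,\E\Bigl(\delta w\sum_js_j\overline{u_j}\Bigr)\\
&\le\frac R\gamma\,\E|\delta w|\le3\ell.
\end{align*}
Let $w_*(x,y)=\min\{w(x),w(y)\}$. Recall that $V,W\ge0$. Combining the last inequality with Lemmas~\ref{l:V}(c), \ref{l:W}(a) and~\ref{l:trace}, we get
\begin{equation}\label{e:mean}
\begin{split}
\E(w_*H)&\le2T\la w,V\ra+\E\bigl(\overline w\,W(\delta u)\bigr)\\
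&\le3\ell+2T(200\gamma+30\gamma)+1\le464\,\ell.
\end{split}
\end{equation}

It remains to pass from this average to $\rho$. This is the only place where the bound on degrees is used. Call a pair $x\sim y$ {\em heavy} if both $P(x,y)$ and $P(y,x)$ are at least $1/(8b)$. The pairs with $P(x,y)<1/(8b)$ contribute at most
$$\sum_x\psi(x)^2w(x)\cdot b\cdot\frac1{8b}=\frac18$$
to $\E w_*$. By symmetry the same is true for the pairs with $P(y,x)<1/(8b)$. On the other hand $\E w_*=1-\frac12\E|\delta w|\ge3/4$ by \eqref{e:dw}. So heavy pairs contribute at least $1/2$ to $\E w_*$. Since $H\ge0$, inequality \eqref{e:mean} shows that $H_{xy}\le928\ell$ for some heavy pair. For this pair
$$\frac{\exp H_{xy}}\rho=\sqrt{P(x,y)P(y,x)}\ge\frac1{8b}.$$
Therefore $\log\rho\le928\ell+\log(8b)\le929\ell$. This proves \eqref{e:goal} and Theorem~\ref{t:core}. \qed

\section{Upper bounds. From fractional colorings to colorings}

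\subsection{Halving}

Let $\Gamma$ and $b$ be as in Theorem~\ref{t:round}. Say that a list of $M$ sets, with repetitions allowed, is an $\alpha$-{\em cover} if each vertex belongs to at least $\alpha M$ of them. Put
$$\tau(M)=\left(\frac{\log^2(bM)}M\right)^{1/270}.$$

\begin{lemma}\label{l:half}
There is an absolute constant $C_0$ with the following property. If $0<\alpha\le1$ and an admissible family $\cC$ contains an $\alpha$-cover of length $2M$, then it contains an $(\alpha-C_0\tau(M))$-cover of length $M$.
\end{lemma}

\begin{proof}
Let $\tau=\tau(M)$. We shall have $C_0\ge10$, so we may assume that $\tau\le1/10$. Then $\gamma=\tau^{15}$ satisfies the assumptions of Theorem~\ref{t:core}, and $500\gamma<2\tau$.

Choose a smooth $1$-periodic function $\theta\colon\R\to[0,1]$ which vanishes outside $[\tau,\frac12-\tau]+\Z$, equals $1$ on $[2\tau,\frac12-2\tau]$, and satisfies $|\theta'|,|\theta''|\le C_1\tau^{-2}$ with an absolute constant $C_1\ge1$. The supports of $\theta(t)$ and $\theta(t+\frac12)$ are at distance at least $2\tau$.

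Let $U_1,U_1',\dots,U_M,U_M'$ be the given cover. Define
\begin{align*}
g_{x,j}(t)&=\mathbf 1_{U_j}(x)\,\theta(t)+\mathbf 1_{U_j'}(x)\,\theta(t+\tfrac12)\in[0,1],\\
h_{x,j}(t)&=\frac{\tau^2}{C_1}\Bigl(g_{x,j}(t)-\int_0^1g_{x,j}\Bigr).
\end{align*}
Take $u_1,\dots,u_M$ from Theorem~\ref{t:core} and let $Z_j=\{x:g_{x,j}(u_j(x))>0\}$. This set is the union of
$$\{x\in U_j:\theta(u_j(x))>0\}\quad\text{and}\quad\{x\in U_j':\theta(u_j(x)+\tfrac12)>0\}.$$
The two parts are disjoint. No edge joins them, because $u_j$ changes by less than $2\tau$ along an edge. Hence $Z_j\in\cC$. For every vertex $x$,
\begin{align*}
\frac{|\{j:x\in Z_j\}|}M&\ge\frac1M\sum_jg_{x,j}(u_j(x))\ge\frac1M\sum_j\int_0^1g_{x,j}-\frac{5C_1\gamma^{1/5}}{\tau^2}\\
&\ge2\alpha\left(\tfrac12-4\tau\right)-5C_1\tau.
\end{align*}
So one can take $C_0=8+5C_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:round}]
Let $k=\lceil1/p\rceil$, and let $\cC_k$ consist of all unions of $k$ members of $\cC$. This family is admissible. The union of $k$ independent copies of the given random set contains each vertex with probability at least $1-1/e>1/2$. Approximating its distribution by one with dyadic rational probabilities, we find in $\cC_k$ a $\frac12$-cover of length $2^r$ for every large $r$.

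Let $K\ge4$, and let $M_0$ be the least power of $2$ with $M_0\ge K\log^2b$. For $M=2^iM_0$, the inequality $\log^2M\le4\sqrt M$ gives
$$\frac{\log^2(bM)}M\le\frac{2\log^2b}M+\frac8{\sqrt M}\le\frac{14}{\sqrt{2^iK}}.$$
So we can fix an absolute constant $K$ for which $C_0\sum_{i\ge0}\tau(2^iM_0)\le1/4$. Repeated application of Lemma~\ref{l:half} to $\cC_k$ now produces a $\frac14$-cover of length $M_0$. In particular, all vertices are covered by $kM_0\le4Kp^{-1}\log^2b$ members of $\cC$.
\end{proof}

\subsection{Dimension growth}

\begin{proof}[Proof of Theorem~\ref{t:control}]
The lower bound is the counting argument of \cite[Section 2]{DS}. Suppose that $m$ $(\lambda,D)$-scattered sets cover $X$, and let $A$ run over their clusters. The sets $N_{\lambda/2}(A)$ corresponding to one color are pairwise disjoint. So for every weight $w$,
$$\sum_Aw(N_{\lambda/2}(A))\le m\,w(X)\le m\sum_Aw(A).$$
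Hence some cluster of positive weight satisfies $w(N_{\lambda/2}(A))\le m\,w(A)$, and $\ex_X(\lambda/2,D)\le m$.

For the upper bound let $Y\subseteq X$ be finite. Let $\Gamma$ be the graph on $Y$ in which distinct points are adjacent if their distance is at most $\lambda$. Its degrees are less than $b=2v_X(\lambda)$, and the $(\lambda,D)$-scattered subsets of $Y$ form an admissible family. By Lemma~\ref{l:frac} and Theorem~\ref{t:round}, $Y$ can be partitioned into at most $C\ex_X(\lambda,D)\log^2b$ scattered sets. This number does not depend on $Y$. A set is $(\lambda,D)$-scattered if all its finite subsets are, so by compactness $X$ itself has such a partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Combine Theorem~\ref{t:control} with Lemma~\ref{l:A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
If the degrees in $X$ are at most $q$, then $v_X(\lambda)\le(q+1)^\lambda$. So (1) follows from Theorem~\ref{t:main}. For (2), take a cover of $X$ by $d_X(\lambda)+1$ colors with uniformly bounded $\lambda$-clusters. A ball of radius $\lambda/2$ meets at most one cluster of each color. By Lemma~\ref{l:oz}, if $X$ does not have property A, then $\liminf_{\lambda\to\infty}\lambda^{-1}\log(d_X(\lambda)+1)>0$.
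\end{proof}

\begin{remark}
The papers \cite{Dr,Oz} use the function $\ad_X(\lambda)$, the least dimension of the nerve of a uniformly bounded cover with Lebesgue number at least $\lambda$. Theorem~\ref{t:gap} holds for this function too. Part (1) follows from the inequality $\ad_X(\lambda/2)\le d_X(\lambda)$ of \cite[Section 1]{DS}. For part (2), suppose that a cover has multiplicity $m$ and that each ball of radius $r$ lies in one of its members $U$. Then the sets $\{x:B(x,r)\subseteq U\}$ cover $X$, and each ball of radius $r$ meets at most $m$ of them. So Lemma~\ref{l:oz} applies.
\end{remark}

For amenable groups the weights can be dispensed with, and controlled dimension growth becomes an isoperimetric quantity. For a finitely generated group $G$ let
$$\iota_G(r,D)=\min\{|N_r(A)|/|A|:\ \emptyset\ne A\subseteq G,\ \diam A\le D\}.$$

\begin{cor}
For every finitely generated group $G$ there is $C_G$ such that
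$$\di{(\lambda,D)}(G)+1\le C_G\,\lambda^2\,\iota_G(\lambda,D)\qquad\text{for all }\lambda\ge1,\ D\ge0.$$
If $G$ is amenable, then also $\di{(\lambda,D)}(G)+1\ge\iota_G(\lambda/2,D)$.
\end{cor}

\begin{proof}
For a finite set $A$ and a weight $w$ we have $\sum_gw(gA)=|A|\,w(G)$, and $N_r(gA)=gN_r(A)$. Averaging over translates therefore gives $\ex_G\le\iota_G$, and the first claim follows from Theorem~\ref{t:control}. Suppose now that $m$ scattered sets cover $G$, and let $\Phi\subseteq G$ be finite. Summing $|N_{\lambda/2}(A)|$ over the clusters $A$ which meet $\Phi$, we get $\iota_G(\lambda/2,D)\,|\Phi|\le m\,|N_{D+\lambda/2}(\Phi)|$. Let $\Phi$ run through a F\o lner sequence.
\end{proof}

Our proof uses a global minimization on finite graphs, followed by compactness. So it does not produce Borel colorings, and Conjecture F(1) of \cite{GMRS} is not settled by it. Theorem~\ref{t:gap} suggests a stronger form of that conjecture.

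\begin{question}
Does every Borel action of a finitely generated amenable group have at most quadratic Borel dimension growth?
\end{question}

\section{Lower bounds for wreath products and the R. Thompson group}\label{s:lower}

It remains to show that the exponent $2$ is optimal. We give $\Z^k$ the $\ell_1$-metric. The next lemma combines a topological theorem with concentration of product measures. A combination of this kind is used for discrepancy problems in \cite{DF}.

\begin{lemma}\label{l:Zk}
If $\lambda\ge\sqrt{2k\log(3k)}$, then $d_{\Z^k}(\lambda)\ge k$.
\end{lemma}

\begin{proof}
Suppose that $\Z^k$ is partitioned into $k$ colors with uniformly bounded $\lambda$-clusters. For $z\in\R^k$ let $\nu_z$ be the distribution of the coordinatewise integer part of $z+\omega$, where $\omega$ is uniform in $[0,1)^k$. This is a product measure on the vertices of a unit cube containing $z$, and it depends continuously on $z$. By the bounded differences inequality \cite{McD}, a $1$-Lipschitz function exceeds its $\nu_z$-mean by $t\ge0$ or more with probability at most $e^{-2t^2/k}$.

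Put $p=1/(3k)$. Applying this inequality to $\pm\dist(\cdot,A)$, we see that any two sets $A,B$ of $\nu_z$-measure at least $p$ satisfy
$$\dist(A,B)\le2\sqrt{\tfrac k2\log(3k)}\le\lambda.$$
So the clusters of one color cannot be divided into two groups, each of measure at least $p$. In particular, each color has at most one cluster of measure greater than $p$. Some color has measure at least $3p$, and that color does have such a cluster. Otherwise we could collect its clusters into a group of measure between $p$ and $2p$, and the remaining ones would have measure at least $p$.

Thus the open sets $O_A=\{z:\nu_z(A)>p\}$, where $A$ runs over the clusters, form a uniformly bounded cover of $\R^k$ of multiplicity at most $k$. This contradicts Lebesgue's covering theorem.
\end{proof}

\begin{remark}
In the other direction, Theorem~\ref{t:main} gives $d_{\Z^k}(\lambda)=O(\lambda^2\log^2k)$ uniformly in $\lambda\ge1$ and $k\ge2$. In particular $d_{\Z^k}(2)$ is not bounded below by any positive power of $k$. This answers the last two parts of \cite[Question 3.9]{DS} in the negative.
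\end{remark}

\begin{theorem}\label{t:lower}
Let $G$ be the R.~Thompson group $F$, or a wreath product $\Z\wr G_0$ where $G_0$ is a finitely generated group of exponential growth. Then there is $c>0$ such that $d_G(\lambda)\ge c\lambda^2/\log^3\lambda$ for all large $\lambda$.
\end{theorem}

\begin{proof}
There is a constant $L$ such that for every $k\ge2$ the group $G$ contains a free abelian subgroup of rank $k$ with a basis of elements of length at most $L\log k$. In the wreath product, take the generators of $k$ copies of $\Z$ indexed by points of a ball of radius $O(\log k)$ in $G_0$. In $F$, take copies of a fixed nontrivial element supported on distinct standard dyadic intervals of length $2^{-n}$, where $n=\lceil\log_2k\rceil$. They have length $O(n)$; see \cite{AGS} and \cite[Section 5]{DS}.

The resulting injective homomorphism $\Z^k\to G$ is $(L\log k)$-Lipschitz, and preimages of uniformly bounded sets are uniformly bounded. Pull back colorings and apply Lemma~\ref{l:Zk}. We obtain $d_G(\lambda)\ge k$ whenever $\lambda\ge L\log k\,\sqrt{2k\log(3k)}$. For small $c$ and large $\lambda$ this holds with $k=\lceil c\lambda^2/\log^3\lambda\rceil$.
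\end{proof}

\begin{cor}
For the solvable group $G=\Z\wr(\Z\wr\Z)$ there are $c,C>0$ such that
$$c\lambda^2/\log^3\lambda\le d_G(\lambda)\le C\lambda^2\qquad\text{for all large }\lambda.$$
The group $F$ satisfies the same inequalities if it has property A, and has exponential dimension growth if it does not.
\end{cor}

\begin{proof}
Solvable groups are amenable, and $\Z\wr\Z$ has exponential growth. Apply Theorems~\ref{t:gap} and~\ref{t:lower}.
\end{proof}

So the two problems about $F$ discussed in \cite{DS}, whether its dimension growth is exponential and whether it fails property A, are equivalent. We do not decide them here, and the recent proof that $F$ is not amenable \cite{OAI} does not decide them either.

\begin{question}
Can the logarithmic factor in Theorem~\ref{t:lower} be removed? Is there a finitely generated group whose dimension growth is exactly quadratic?
\end{question}

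\begin{thebibliography}{BNSWW}

\bibitem[AGS]{AGS} G.~Arzhantseva, V.~Guba, M.~Sapir, {\em Metrics on diagram groups and uniform embeddings in a Hilbert space}, Comment. Math. Helv. 81 (2006), 911--929.

\bibitem[ANWZ]{ANWZ} G.~Arzhantseva, G.~Niblo, N.~Wright, J.~Zhang, {\em A characterization for asymptotic dimension growth}, Algebr. Geom. Topol. 18 (2018), 493--524.

\bibitem[BNSWW]{BNSWW} J.~Brodzki, G.~Niblo, J.~\v Spakula, R.~Willett, N.~Wright, {\em Uniform local amenability}, J. Noncommut. Geom. 7 (2013), 583--603.

\bibitem[CTWY]{CTWY} X.~Chen, R.~Tessera, X.~Wang, G.~Yu, {\em Metric sparsification and operator norm localization}, Adv. Math. 218 (2008), 1496--1511.

\bibitem[Dr]{Dr} A.~Dranishnikov, {\em Groups with a polynomial dimension growth}, Geom. Dedicata 119 (2006), 1--15.

\bibitem[DS]{DS} A.~Dranishnikov, M.~Sapir, {\em On the dimension growth of groups}, arXiv:1008.3868v4.

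\bibitem[DF]{DF} M.~Dupr\'e la Tour, K.~Fujii, {\em Discrepancy and fair division for non-additive valuations}, preprint, 2025.

\bibitem[GMRS]{GMRS} J.~Greb\'ik, A.~Marks, V.~Rozho\v n, F.~Shinko, {\em Borel dimension growth and hyperfiniteness}, arXiv:2608.22565.

\bibitem[Gr1]{Gr1} M.~Gromov, {\em Asymptotic invariants of infinite groups}, Geometric Group Theory, Vol.~2, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[Gr2]{Gr2} M.~Gromov, {\em Spaces and questions}, Geom. Funct. Anal. (2000), Special Volume, Part I, 118--161.

\bibitem[GHW]{GHW} E.~Guentner, N.~Higson, S.~Weinberger, {\em The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005), 243--268.

\bibitem[Ka]{Ka} T.~Kato, {\em Perturbation theory for linear operators}, Springer, 1966.

\bibitem[Le]{Le} P.-F.~Leung, {\em On the stability of harmonic maps}, Harmonic Maps, Lecture Notes in Math. 949, Springer, 1982, 122--129.

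\bibitem[Lo]{Lo} L.~Lov\'asz, {\em On the ratio of optimal integral and fractional covers}, Discrete Math. 13 (1975), 383--390.

\bibitem[Ma]{Ma} J.~Matou\v sek, {\em Geometric discrepancy}, Springer, 1999.

\bibitem[McD]{McD} C.~McDiarmid, {\em On the method of bounded differences}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser. 141, 148--188.

\bibitem[MMMO]{MMMO} S.~Mei, T.~Misiakiewicz, A.~Montanari, R.~Oliveira, {\em Solving SDPs for synchronization and MaxCut problems via the Grothendieck inequality}, Proceedings of COLT 2017.

\bibitem[OAI]{OAI} OpenAI, {\em Thompson's group $F$ is nonamenable}, preprint, September 2026.

\bibitem[Op]{Op} I.~Oppenheim, {\em An intermediate quasi-isometric invariant between subexponential asymptotic dimension growth and Yu's property A}, Internat. J. Algebra Comput. 24 (2014), 909--922.

\bibitem[Oz]{Oz} N.~Ozawa, {\em Metric spaces with subexponential asymptotic dimension growth}, Internat. J. Algebra Comput. 22 (2012); arXiv:1108.3165.

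\bibitem[Yu]{Yu} G.~Yu, {\em The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.

\end{thebibliography}

\end{document}
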